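\documentclass{amsart}
\usepackage{amssymb,amsfonts,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Ind{\setbox0=\hbox{$x$}\kern\wd0\hbox to 0pt{\hss$\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\M}{\mathbb{M}}

\title{Transitivity of Kim-independence over arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Kim-independence to arbitrary base sets, and even to hyperimaginary bases, in every NSOP$_1$ theory. No existence axiom for forking is assumed. The resulting relation is transitive, its Morley sequences witness Kim-dividing, and each of these properties characterizes NSOP$_1$. It is also symmetric and satisfies the independence theorem for Lascar strong types. It follows that every NSOP$_1$ theory is G-compact, and that in such a theory Kim-independence coincides with generic stability independence over all sets.
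\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kim-independence does for NSOP$_1$ theories much of what non-forking does for simple ones. Kaplan and Ramsey introduced it in \cite{KR20}, where they proved Kim's lemma, symmetry and the independence theorem. In \cite{KR21} they showed that it is transitive, that its Morley sequences witness Kim-dividing, and that each of these two properties is equivalent to NSOP$_1$. The reach of this theory has since become clearer: by theorems of Mutchnik \cite{Mut26} and Chernikov \cite{Che26}, the classes NSOP$_1$, NSOP$_2$ and NSOP$_3$ coincide.

Unlike their counterparts in simplicity theory, these results require the base to be a model. The reason is that Kim-dividing is dividing along a Morley sequence in an invariant type, and a type over a set need not have an invariant extension. Dobrowolski, Kim and Ramsey \cite{DKR22} used non-forking Morley sequences instead. They obtained Kim's lemma, symmetry and the independence theorem over sets under the \emph{existence axiom}, which says that no type forks over its own domain. Under the same axiom, Chernikov, Kim and Ramsey \cite{CKR23} proved transitivity and witnessing over sets, and Bossut \cite{Bos22} treated hyperimaginaries under a corresponding hypothesis. But Mutchnik \cite{Mut24} found an NSOP$_1$ theory in which the axiom fails. Without it, two partial results are available. Kim, Kim and Lee \cite{KKL24} showed that no type Kim-forks over its domain in the sense of \cite{DKR22}. Kaplan, Ramsey and Simon \cite{KRS23} defined a relation $\ind^{\mathrm{GS}}$ over all sets which satisfies extension and left transitivity in any theory, and which agrees with Kim-independence over models of an NSOP$_1$ theory. Neither result provides symmetry, witnessing or an independence theorem over sets.

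We remove the existence axiom. This requires a new definition, because that of \cite{DKR22} can degenerate (Example \ref{example}). Ours comes from the fundamental order of Lascar and Poizat \cite{LP79}. For a model $M \supseteq A$, call $\tp(b/M)$ \emph{extremal} over $A$ if the set of $L(A)$-formulas it represents is minimal among the extensions of $\tp(b/A)$ to models. Extremal extensions always exist. We say that $\varphi(x;b)$ \emph{Kim-divides over $A$} if it Kim-divides over a model $M \supseteq A$ for which $\tp(b/M)$ is extremal over $A$. In an NSOP$_1$ theory this agrees with \cite{KR20} over models, and with \cite{DKR22} under the existence axiom. Our main result is the following.

\begin{thm*}
For a complete theory $T$, the following are equivalent:
\begin{enumerate}
\item $T$ is NSOP$_1$.
\item Transitivity over arbitrary sets: if $A \subseteq B$, $a \ind^K_A B$ and $a \ind^K_B c$, then $a \ind^K_A Bc$.
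\item Witnessing over arbitrary sets: if $\varphi(x;b_0)$ Kim-divides over $A$ and $\langle b_i : i<\omega\rangle$ is an $\ind^K$-Morley sequence over $A$, then $\{\varphi(x;b_i) : i<\omega\}$ is inconsistent.
\end{enumerate}
If $T$ is NSOP$_1$, then over every set $\ind^K$ also satisfies existence, extension, symmetry and the independence theorem for Lascar strong types. All of these properties, including (2) and (3), hold over hyperimaginary bases as well.
\end{thm*}

The implication (1)$\implies$(2) is Theorem \ref{transitivity}, and (1)$\implies$(3) is Theorem \ref{witnessing}. The converses follow quickly from \cite{KR20,KR21}, as explained in Proposition \ref{converse}. The remaining assertions are Corollary \ref{basic} and Theorems \ref{symmetry} and \ref{IT}. Mutchnik \cite{Mut24} reports work of Kaplan and Ramsey in which Kim-independence is said to be \emph{defined over sets} when some relation on sets has this list of properties, along with monotonicity and strong finite character, and in which such a relation is shown to be unique. Our theorem supplies one in every NSOP$_1$ theory.

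The proofs use the theory over models as a black box, and the work lies in choosing the models. A type can have many inequivalent extremal extensions. We first show that they all give the same notion of Kim-dividing, by comparing paths and combs in an indiscernible tree as in \cite[Section 5]{KR20} and \cite{DKR22}. We then show that an independent pair remains independent over a model for which the whole pair is extremal. Everything else is deduced from these two steps. The classes of the fundamental order correspond to the ind-definable partial types used in \cite{KRS23}, and our use of minimal classes is close in spirit to Hrushovski's definability patterns \cite{Hru19}.

Section \ref{applications} contains the independence theorem and some consequences. Every NSOP$_1$ theory is G-compact, which \cite{DKR22} proved under the existence axiom. Kim-dividing over a set can be described by the original definition, with invariant partial types in place of invariant complete types. Finally, $\ind^K = \ind^{\mathrm{GS}}$ over all sets, which answers \cite[Question 2.6]{KRS23} for NSOP$_1$ theories.

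\section{Preliminaries}

We work in a monster model $\M$ of a complete $L$-theory $T$. The letters $a,b,c,d$ denote small, possibly infinite, tuples from $\M$, and $M,N$ denote small elementary submodels. Sets are identified with enumerations of them.

\subsection{Kim-independence over models}

We write $c \ind^u_M b$ if $\tp(c/Mb)$ is finitely satisfiable in $M$. This relation has extension on both sides. That is, if $c \ind^u_M b$, then for any $a$ there is $c' \equiv_{Mb} c$ with $c' \ind^u_M ab$, and for any $d$ there is $d' \equiv_{Mc} d$ with $cd' \ind^u_M b$. An \emph{heir sequence} over $M$ is an $M$-indiscernible sequence with $b_{<i} \ind^u_M b_i$ for all $i$. Reversing a coheir sequence shows that every tuple begins an heir sequence of any prescribed length. A partial type $r(x,y)$ is \emph{consistent along} a sequence $\langle b_i : i<\omega\rangle$ if $\bigcup_i r(x,b_i)$ is consistent.

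\begin{defn}\label{olddef}
A formula $\varphi(x;b)$ \emph{Kim-divides over $M$} if $\varphi$ is inconsistent along a Morley sequence over $M$ in some global $M$-invariant extension of $\tp(b/M)$. It \emph{Kim-forks over $M$} if it implies a finite disjunction of such formulas. A partial type Kim-divides or Kim-forks if it implies a formula which does. We write $a \ind^K_M b$ if $\tp(a/Mb)$ does not Kim-fork over $M$. An \emph{$\ind^K$-Morley sequence} over $M$ is an $M$-indiscernible sequence with $b_i \ind^K_M b_{<i}$ for all $i$.
\end{defn}

\begin{fact}\label{array}\cite[Proposition 2.4]{KR20}
$T$ has SOP$_1$ if and only if there are a formula $\varphi(x;y)$, some $k<\omega$ and pairs $\bar c_i = (c_{i,0},c_{i,1})$ for $i<\omega$ such that $c_{i,0} \equiv_{\bar c_{<i}} c_{i,1}$ for all $i$, the set $\{\varphi(x;c_{i,0}) : i<\omega\}$ is consistent, and the set $\{\varphi(x;c_{i,1}) : i<\omega\}$ is $k$-inconsistent.
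\end{fact}

\begin{fact}\label{models}
Suppose $T$ is NSOP$_1$ and $M \models T$.
\begin{enumerate}
\item Kim-forking and Kim-dividing over $M$ coincide. A partial type over $Mb$ which does not Kim-divide over $M$ has a realization $a$ with $a \ind^K_M b$ \cite[Propositions 3.19 and 3.20]{KR20}.
\item Symmetry: $a \ind^K_M b$ if and only if $b \ind^K_M a$ \cite[Theorem 8.1]{KR20}.
\item The independence theorem: if $a_0 \equiv_M a_1$, $a_0 \ind^K_M b$, $a_1 \ind^K_M c$ and $b \ind^K_M c$, then some $a$ satisfies $a \equiv_{Mb} a_0$, $a \equiv_{Mc} a_1$ and $a \ind^K_M bc$ \cite[Theorem 8.1]{KR20}.
\item Transitivity: if $M \prec N$, $a \ind^K_M N$ and $a \ind^K_N b$, then $a \ind^K_M Nb$ \cite[Theorem 3.4]{KR21}.
\item Witnessing: if $I$ is an $\ind^K$-Morley sequence over $M$ beginning with $b$ and $r(x,y)$ is a partial type over $M$, then $r(x,b)$ Kim-divides over $M$ if and only if $r$ is inconsistent along $I$ \cite[Corollary 5.2]{KR21}.
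\end{enumerate}
\end{fact}

By symmetry, heir sequences are $\ind^K$-Morley in an NSOP$_1$ theory. So, by (5) and Ramsey's theorem, $a \ind^K_M b$ holds if and only if $b$ begins an heir sequence over $M$ which is $Ma$-indiscernible.

A tree $(b_\eta)_{\eta \in \omega^{<\omega}}$ is \emph{$s$-indiscernible} over $M$ if the type over $M$ of $b_{\bar\eta}$ depends only on the quantifier-free type of $\bar\eta$, in the language with the tree order, the meet, the lexicographic order and a predicate for each level.

\begin{fact}\label{modeling}\cite[Theorem 4.3]{KKS14}
For every tree $(a_\eta)_{\eta\in\omega^{<\omega}}$ and every $M$, there is a tree $(b_\eta)_{\eta\in\omega^{<\omega}}$, $s$-indiscernible over $M$, with the following property. If an $L(M)$-formula holds of $a_{\bar\nu}$ for every $\bar\nu$ with the same quantifier-free type as $\bar\eta$, then it holds of $b_{\bar\eta}$.
\end{fact}

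\subsection{Hyperimaginary bases}

The letters $e,f$ denote \emph{hyperimaginaries}, that is, classes of tuples under $\emptyset$-type-definable equivalence relations. A tuple in the class is a \emph{representative}. Sets are a special case, and a reader interested only in sets may take $e$ and $f$ to be sets throughout. We use the following standard notions and facts; see \cite{Cas11}.

We write $a \equiv_e b$ if $a$ and $b$ are conjugate under $\Aut(\M/e)$. A \emph{model over $e$} is a model containing a representative of $e$. A \emph{partial type over $e$} is a partial type whose solution set is invariant under $\Aut(\M/e)$. It is equivalent to a partial type with parameters in any given representative of $e$, hence in any given model over $e$.

The relation $\equiv_e$ is defined by a partial type over $e$, and it holds of two tuples if it holds of all corresponding finite subtuples. In particular the orbit of $a$ is defined by a partial type $\tp(a/e)$. If $r(x,y) = \tp(ab/e)$, then $r(x,b)$ is $\tp(a/eb)$. By Ramsey's theorem and compactness, every $e$-indiscernible sequence is indiscernible over some model over $e$.

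We write $a \equiv^L_e b$, and say that $a$ and $b$ have the same \emph{Lascar strong type} over $e$, if they are conjugate under the group generated by the groups $\Aut(\M/N)$, for $N$ a model over $e$.

\subsection{The fundamental order}

In this subsection $T$ is arbitrary and all models are models over $e$.

\begin{defn}
The \emph{class} of $\tp(b/M)$ over $e$ is
\[
\cl_e(b/M) = \{(b',c) : b'c \equiv_e bc_1 \text{ for some } c_1 \text{ with } c_1 \ind^u_M b\}.
\]
\end{defn}

If $e$ is a set $A$, then $(b',c) \in \cl_A(b/M)$ says that every $L(A)$-formula $\psi(y,z)$ true of $b'c$ is \emph{represented} in $\tp(b/M)$, meaning that $\models \psi(b,m)$ for some $m$ from $M$. So inclusion of classes is the fundamental order of \cite{LP79}. Note that $(b,M) \in \cl_e(b/M)$, and that membership in a class passes to subtuples in either coordinate.

\begin{lem}\label{classes}
Let $C = \cl_e(b/M)$.
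\begin{enumerate}
\item For each tuple of variables $z$, the condition $(y,z) \in C$ is defined by a partial type over $e$. Moreover, $(b',c) \in C$ if $(b'_0,c_0) \in \cl_e(b_0/M)$ for all finite subtuples $c_0$ of $c$ and all corresponding finite subtuples $b_0,b_0'$ of $b,b'$.
\item Let $r(y,z)$ be a partial type over $e$ such that $r(b,m)$ holds for all tuples $m$ from $M$. Then $r(b',c)$ holds whenever $(b',c) \in C$.
\item $\cl_e(b'/M') \subseteq C$ if and only if $(b',M') \in C$.
\item If $(b',c) \in C$, then for any $d$ there is $b'' \equiv_{ec} b'$ with $(b'',cd) \in C$.
\item If $(b',c) \in C$, then for any $a$ there is $a'$ with $(a'b',c) \in \cl_e(ab/M)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The conditions $yz \equiv_e bz_1$ and $z_1 \ind^u_M b$ are type-definable and have finite character. Both assertions follow by compactness.

(2) We may assume that $b' = b$, that $c \ind^u_M b$, and that $r$ has its parameters in $M$. A formula of $r(b,z)$ which failed for $c$ would fail for a tuple from $M$.

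(3) If $(b',M') \in C$, apply (2) to $\tp(b'/M')$ and the partial type given by (1). The converse is clear.

For (4) and (5), we may again assume that $b' = b$ and $c \ind^u_M b$. For (4), choose $d' \equiv_{Mc} d$ with $cd' \ind^u_M b$, and then $b''$ with $b''cd \equiv_M bcd'$. For (5), choose $c' \equiv_{Mb} c$ with $c' \ind^u_M ab$, and then $a'$ with $a'bc \equiv_M abc'$.
\end{proof}

\begin{defn}
A class over $e$ is \emph{extremal} if it is minimal under inclusion. We say that $\tp(b/M)$ is \emph{extremal over $e$} if $\cl_e(b/M)$ is extremal.
\end{defn}

\begin{lem}\label{extremal}
\text{ }
\begin{enumerate}
\item For any $b$ and $N$, there is $M$ such that $\tp(b/M)$ is extremal over $e$ and $(b,M) \in \cl_e(b/N)$.
\item Extremality of $\tp(b/M)$ over $e$ passes to subtuples of $b$ and to submodels of $M$. It holds for $b$ if it holds for all finite subtuples of $b$.
\item If $\tp(b/M)$ is extremal over $e$, then for any $a$ there is $a'$ such that $\tp(a'b/M)$ is extremal over $e$ and $(a'b,M) \in \cl_e(ab/M)$.
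\end{enumerate}
\end{lem}

\begin{proof}
(1) Given a chain of classes $C_i$, each condition $(y,N) \in C_i$ is type-definable and consistent, by Lemma \ref{classes}(1) and (4). If $b'$ realizes all of them, then $\cl_e(b'/N)$ is contained in every $C_i$. So by Zorn's lemma, $\cl_e(b/N)$ contains an extremal class $\cl_e(b'/M')$. Then $b' \equiv_e b$, and we move $b'$ to $b$ by an automorphism over $e$.

(2) Suppose $\tp(ab/M)$ is extremal and $(b',M') \in \cl_e(b/M)$. By Lemma \ref{classes}(5), there is $a'$ with $(a'b',M') \in \cl_e(ab/M)$. By minimality $(ab,M) \in \cl_e(a'b'/M')$, so $(b,M) \in \cl_e(b'/M')$. Thus $\tp(b/M)$ is extremal. Passing to a submodel can only shrink the class. For the last assertion, suppose $(b',M') \in \cl_e(b/M)$. Then $(b_0,M) \in \cl_e(b_0'/M')$ for all corresponding finite subtuples, so $(b,M) \in \cl_e(b'/M')$ by Lemma \ref{classes}(1).

(3) By (1), choose $M'$ with $\tp(ab/M')$ extremal and $(ab,M') \in \cl_e(ab/M)$. Then $(b,M') \in \cl_e(b/M)$, so $(b,M) \in \cl_e(b/M')$ by minimality. Lemma \ref{classes}(5) gives $a'$ with $(a'b,M) \in \cl_e(ab/M')$, as required.
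\end{proof}

\begin{defn}
We say that $\tp(b/M)$ is \emph{existentially closed over $e$} if $(b,Mc) \in \cl_e(b/M)$ implies $c \ind^u_M b$, for every $c$.
\end{defn}

\begin{lem}\label{ec}
For any $b$ and $M_0$, there is $M \supseteq M_0$ such that $\cl_e(b/M) = \cl_e(b/M_0)$ and $\tp(b/M)$ is existentially closed over $e$.
\end{lem}

\begin{proof}
Let $C = \cl_e(b/M_0)$, and call a model $N \supseteq M_0$ \emph{admissible} if $(b,N) \in C$. In that case $\cl_e(b/N) = C$. Admissibility is preserved by unions of chains. Starting from an admissible $N$, consider in turn each formula $\psi(b,z)$ with $\psi \in L(N)$. If some admissible extension of the current model contains a solution, pass to such an extension. Repeat this process $\omega$ times, starting from $M_0$, and let $M$ be the union.

Suppose $(b,Mc) \in C$ and $\models \psi(b,c)$, where $\psi \in L(M)$. By Lemma \ref{classes}(4) and an automorphism, $Mc$ is contained in an admissible model. Hence a solution of $\psi(b,z)$ was added when this formula was considered.
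\end{proof}

\begin{defn}
Let $C$ be a class over $e$. A \emph{$C$-sequence} is an $e$-indiscernible sequence $\langle b_i : i<\omega\rangle$ with $(b_i,b_{<i}) \in C$ for all $i$. It is a \emph{$C$-sequence over $M$} if it is $M$-indiscernible and $(b_i,Mb_{<i}) \in C$ for all $i$.
\end{defn}

\begin{rem}\label{Cseq}
The following are immediate from the definitions and Lemma \ref{classes}.
\begin{enumerate}
\item If $C = \cl_e(b/M)$, then every heir sequence over $M$ beginning with $b$ is a $C$-sequence over $M$.
\item If in addition $\tp(b/M)$ is existentially closed over $e$, then every $C$-sequence over $M$ beginning with $b$ is an heir sequence over $M$.
\item Suppose $I$ is an $Ma$-indiscernible $C$-sequence over $M$ and $(a'I',M') \in \cl_e(aI/M)$. Then $I'$ is an $M'a'$-indiscernible $C$-sequence over $M'$. This is an instance of Lemma \ref{classes}(2).
\end{enumerate}
\end{rem}

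\section{Kim's lemma holds over every base}

In this section we define Kim-dividing over $e$ and show that it can be computed over any model for which the parameters are extremal. We first treat a single extremal class, and then use a tree to compare two classes.

\begin{defn}\label{newdef}
Let $r(x,y)$ be a partial type over $e$, for instance a formula over a set. We say that $r(x,b)$ \emph{Kim-divides} (\emph{Kim-forks}) \emph{over $e$} if it Kim-divides (Kim-forks) over some model $M$ over $e$ for which $\tp(b/M)$ is extremal over $e$. We write $a \ind^K_e b$ if $\tp(a/eb)$ does not Kim-fork over $e$, and $a \ind^K_e f$ if $a \ind^K_e d$ for some representative $d$ of $f$. An \emph{$\ind^K$-Morley sequence over $e$} is an $e$-indiscernible sequence with $b_i \ind^K_e b_{<i}$ for all $i$.
\end{defn}

When the base is a model, Definition \ref{olddef} is meant until the two definitions are identified in Corollary \ref{computing}. \emph{Except in Section \ref{conversesection}, we assume from now on that $T$ is NSOP$_1$.} In particular, Kim-forking and Kim-dividing over $e$ coincide, by Fact \ref{models}(1).

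\begin{lem}\label{oneclass}
Let $C = \cl_e(b/M)$ be extremal, let $I$ be any $C$-sequence, and let $r(x,y)$ be a partial type over $e$. Then $r(x,b)$ Kim-divides over $M$ if and only if $r$ is inconsistent along $I$.
\end{lem}

\begin{proof}
By Lemma \ref{ec}, fix $N$ such that $\cl_e(b/N) = C$ and $\tp(b/N)$ is existentially closed over $e$. We claim that $I$ is conjugate over $e$ to an heir sequence over $N$ beginning with $b$.

Write $I = \langle b_i : i<\omega\rangle$. Applying Lemma \ref{classes}(4) to one term at a time, we may replace $I$ by a conjugate over $e$ which satisfies $(b_i,Nb_{<i}) \in C$ for all $i$. Extracting an $N$-indiscernible sequence preserves these conditions and the type of $I$ over $e$. So we may assume that $I$ is a $C$-sequence over $N$. By minimality $\cl_e(b_0/N) = C$, and hence $(b,N) \in \cl_e(b_0/N)$. Lemma \ref{classes}(5) now gives a sequence $I'$ beginning with $b$ such that $(I',N) \in \cl_e(I/N)$. Then $I' \equiv_e I$, and $I'$ is an heir sequence over $N$ by Remark \ref{Cseq}(3) and (2). This proves the claim.

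By Fact \ref{models}(5), $r$ is inconsistent along $I$ if and only if $r(x,b)$ Kim-divides over $N$. So the answer is the same for all $C$-sequences. An heir sequence over $M$ beginning with $b$ is one of them, and we conclude by Fact \ref{models}(5) over $M$.
\end{proof}

\begin{thm}\label{kimslemma}
Suppose $\tp(b/M_0)$ and $\tp(b/M_1)$ are extremal over $e$, and $r(x,y)$ is a partial type over $e$. Then $r(x,b)$ Kim-divides over $M_0$ if and only if it Kim-divides over $M_1$.
\end{thm}

\begin{proof}
Let $C_t = \cl_e(b/M_t)$ for $t = 0,1$. By Lemma \ref{oneclass}, it is enough to find a $C_0$-sequence and a $C_1$-sequence such that $r$ is consistent along both or along neither. For a tree of tuples, write $b_{\unrhd\eta}$ and $b_{\rhd\eta}$ for the tuples indexed by the extensions and the proper extensions of $\eta$.

\textbf{Claim}: There is a tree $(b_\eta)_{\eta\in\omega^{<\omega}}$ such that, for all $\eta$ and $j$,
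\begin{enumerate}[(a)]
\item $(b_\eta, b_{\rhd\eta}) \in C_0$;
\item $\bigl(b_{\eta^\frown j}, (b_{\unrhd \eta^\frown i})_{i<j}\bigr) \in C_1$.
\end{enumerate}

\emph{Proof of claim}: By Lemma \ref{classes}(1) and compactness, it suffices to build such a tree indexed by $\omega^{\leq n}$ for each $n$. For $n = 0$, take $b$. Suppose $S$ is such a tree indexed by $\omega^{\leq n}$. Its root realizes $\tp(b/e)$. By Lemma \ref{classes}(4), we can successively choose conjugates $S_0,S_1,\ldots$ of $S$ over $e$ such that the root $b^j$ of $S_j$ satisfies $(b^j,S_{<j}) \in C_1$. By the same lemma, choose $b_\emptyset$ with $(b_\emptyset,S_{<\omega}) \in C_0$. Placing $S_j$ above the node $\langle j\rangle$ gives the next tree. \qed

Fix a model $M$ over $e$. Conditions (a) and (b) are expressed by formulas over $M$, each imposed on all tuples of nodes with a given quantifier-free type. By Fact \ref{modeling}, we may therefore assume that the tree is $s$-indiscernible over $M$.

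Put $c_{i,0} = b_{0^i{}^\frown 0}$, $c_{i,1} = b_{0^i{}^\frown 1}$ and $\bar c_i = (c_{i,0},c_{i,1})$. Then
\[
c_{i,0} \equiv_{M\bar c_{<i}} c_{i,1}, \qquad (c_{i,0},c_{>i,0}) \in C_0, \qquad (c_{i,1},c_{>i,1}) \in C_1.
\]
The first statement holds by $s$-indiscernibility and the second by (a). The third holds by (b), since $0^j{}^\frown 1$ extends $0^i{}^\frown 0$ for $j>i$. By Ramsey's theorem and compactness, there is an $M$-indiscernible sequence $\langle \bar c_i : i \in \mathbb{Z}\rangle$ with the same three properties. Then $\langle c_{-i,t} : i<\omega\rangle$ is a $C_t$-sequence for $t=0,1$.

Suppose $r$ were consistent along one of these and inconsistent along the other. By indiscernibility and compactness, some $L(M)$-formula implied by $r$ would be consistent along one of the two columns $\langle c_{i,t} : i<\omega\rangle$ and $k$-inconsistent along the other, for some $k$. After adding its parameters to the tuples $c_{i,t}$, and exchanging the columns if necessary, Fact \ref{array} would show that $T$ has SOP$_1$.
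\end{proof}

\begin{cor}\label{computing}
Suppose $\tp(b/M)$ is extremal over $e$.
\begin{enumerate}
\item For a partial type $r(x,y)$ over $e$, the type $r(x,b)$ Kim-divides over $e$ if and only if it Kim-divides over $M$.
\item $a \ind^K_e b$ if and only if there is $a' \equiv_{eb} a$ with $a' \ind^K_M b$.
\end{enumerate}
Moreover, Definitions \ref{olddef} and \ref{newdef} agree when $e$ is a model.
\end{cor}

\begin{proof}
(1) is Theorem \ref{kimslemma}, and (2) follows by Fact \ref{models}(1). For the last assertion, note that $\tp(b/N)$ is always extremal over $N$. Indeed, if $(b',N') \in \cl_N(b/N)$, then $b' \equiv_N b$ and $N \subseteq N'$, so $(b,N) \in \cl_N(b'/N')$.
\end{proof}

\begin{cor}\label{basic}
The relation $\ind^K$ is automorphism-invariant and has the following properties over every $e$.
\begin{enumerate}
\item Monotonicity: if $aa' \ind^K_e bb'$, then $a \ind^K_e b$.
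\item Existence and extension: $a \ind^K_e \emptyset$. If $a \ind^K_e b$, then for any $c$ there is $a' \equiv_{eb} a$ with $a' \ind^K_e bc$.
\item Finite character: $a \ind^K_e b$ holds if it holds for all finite subtuples of $a$ and $b$.
\item For fixed $b$, the condition ``$y \equiv_e b$ and $x \ind^K_e y$'' is defined by a partial type over $e$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $M$ over which the entire right-hand tuple ($bb'$, $bc$ or $b$) is extremal. Its subtuples are then extremal too, by Lemma \ref{extremal}(2). By Corollary \ref{computing}(2), statements (1) and (2) reduce to the same statements over $M$, and (3) reduces to finite character over $M$ and compactness. The condition in (4) says that there is $x'$ with $xy \equiv_e x'b$ and $x' \ind^K_M b$, and this is type-definable.
\end{proof}

\begin{rem}\label{setremark}
Let $A$ be a set. Choosing one model over which all the parameters involved are extremal, we see that a formula which implies a finite disjunction of formulas Kim-dividing over $A$ itself Kim-divides over $A$. Also, $a \ind^K_A b$ holds exactly when no formula in $\tp(a/Ab)$ Kim-divides over $A$, which gives strong finite character. Finally, a formula which Kim-divides over $A$ divides over a model containing $A$, and so divides over $A$.
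\end{rem}

\subsection{An example}

In \cite{DKR22}, a formula is said to Kim-divide over $A$ if it is inconsistent along a non-forking Morley sequence over $A$. This wording cannot be retained once the existence axiom is dropped.

\begin{exmp}\label{example}
By \cite[Theorem 1.5]{Mut24}, there is an NSOP$_1$ theory $T_0$, with two sorts $P$ and $O$, in which the existence axiom fails. After naming parameters, some consistent formula $\theta(x)$ over $\emptyset$ forks over $\emptyset$. Let $T_1$ be the one-sorted theory of the set $\theta(\M) \times P \times O$ with its full induced structure. It is bi-interpretable with $T_0$, so it is NSOP$_1$. Pulling back along the first projection shows that $x = x$ forks over $\emptyset$ in $T_1$.

Thus no non-empty tuple begins a non-forking Morley sequence over $\emptyset$. With the wording of \cite{DKR22}, no consistent formula would Kim-fork over $\emptyset$, and any two tuples would be independent. The independence theorem would then fail: for distinct $b \equiv^L c$, it would amalgamate $x = b$ with $x = c$.
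\end{exmp}

\section{Kim-independence is symmetric}

Corollary \ref{computing} makes the right-hand side of an independent pair extremal over a model. The next lemma makes both sides extremal at once. The point is that over an existentially closed type, independence is certified by a $C$-sequence, and this certificate survives when we pass to a smaller class.

\begin{lem}\label{lifting}
Suppose $b \ind^K_e c$, and $\tp(c/M)$ is extremal and existentially closed over $e$. Then there is $b' \equiv_{ec} b$ such that $b' \ind^K_M c$ and $\tp(b'c/M)$ is extremal over $e$.
\end{lem}

\begin{proof}
By Corollary \ref{computing}(2), we may assume $b \ind^K_M c$. Let $I$ be an heir sequence over $M$ which begins with $c$ and is $Mb$-indiscernible. It is a $C$-sequence over $M$, where $C = \cl_e(c/M)$. By Lemma \ref{extremal}(3), there are $b'$ and a sequence $I'$ beginning with $c$ such that $\tp(b'I'/M)$ is extremal over $e$ and $(b'I',M) \in \cl_e(bI/M)$.

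In particular $b'c \equiv_e bc$, and $\tp(b'c/M)$ is extremal by Lemma \ref{extremal}(2). By Remark \ref{Cseq}(3), $I'$ is an $Mb'$-indiscernible $C$-sequence over $M$. By Remark \ref{Cseq}(2), it is an heir sequence over $M$. Hence $b' \ind^K_M c$.
\end{proof}

\begin{thm}\label{symmetry}
If $b \ind^K_e c$, then there is a model $M$ over $e$ such that $\tp(bc/M)$ is extremal over $e$ and $b \ind^K_M c$. Consequently, $b \ind^K_e c$ if and only if $c \ind^K_e b$.
\end{thm}

\begin{proof}
By Lemmas \ref{extremal}(1) and \ref{ec}, there is a model as in the hypothesis of Lemma \ref{lifting}. Apply that lemma, and move $b'$ to $b$ by an automorphism over $ec$. This gives the first assertion. Now $c \ind^K_M b$ by symmetry over $M$, and $\tp(b/M)$ is extremal over $e$. So $c \ind^K_e b$ by Corollary \ref{computing}(2).
\end{proof}

\begin{cor}\label{classind}
If $N$ is a model over $e$, $a \ind^K_e N$ and $(a',c) \in \cl_e(a/N)$, then $a' \ind^K_e c$.
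\end{cor}

\begin{proof}
By symmetry and monotonicity, $m \ind^K_e a$ for every tuple $m$ from $N$. By Corollary \ref{basic}(4) and Lemma \ref{classes}(2), $c \ind^K_e a'$. Now apply symmetry again.
\end{proof}

\section{Transitivity holds over every base}

We show that an independent enlargement of the base does not change which partial types Kim-divide. The main step is Proposition \ref{mutual}. Given a model $N$ with $a \ind^K_e N$, it produces an extremal model $M$ such that $a$ is independent from each of the two models over the other. Kim's lemma over the set $MN$, which need not be a model, then lets us compare them.

\begin{lem}\label{biggerbase}
If $a \ind^K_e f$, then there is a model $N$ over $ef$ such that $\tp(a/N)$ is extremal over $ef$ and $a \ind^K_e N$.
\end{lem}

\begin{proof}
By extension and an automorphism, there is a model $N_0$ over $ef$ with $a \ind^K_e N_0$. By Lemma \ref{extremal}(1), choose $N$ such that $\tp(a/N)$ is extremal over $ef$ and $(a,N) \in \cl_{ef}(a/N_0)$. This class is contained in $\cl_e(a/N_0)$, so $a \ind^K_e N$ by Corollary \ref{classind}.
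\end{proof}

\begin{lem}\label{twomodels}
Suppose $M$ and $N$ are models over $e$ with $a \ind^K_M N$ and $a \ind^K_N M$. For a partial type $r(x,y)$ over $e$, the type $r(x,a)$ Kim-divides over $M$ if and only if it Kim-divides over $N$.
\end{lem}

\begin{proof}
By Lemma \ref{biggerbase}, there is a model $M_1 \supseteq MN$ such that $\tp(a/M_1)$ is extremal over $MN$ and $a \ind^K_M M_1$. An heir sequence over $M_1$ beginning with $a$ is $\ind^K$-Morley over $M_1$. It is also $\ind^K$-Morley over $M$, by Corollary \ref{classind} with base $M$. So by Fact \ref{models}(5), $r(x,a)$ Kim-divides over $M$ if and only if it Kim-divides over $M_1$. By Corollary \ref{computing}(1), this holds if and only if it Kim-divides over the set $MN$. The same argument applies with $M$ and $N$ exchanged.
\end{proof}

\begin{prop}\label{mutual}
Suppose $N$ is a model over $e$ and $a \ind^K_e N$. Then there is a model $M$ over $e$ such that $\tp(a/M)$ is extremal over $e$, $a \ind^K_M N$ and $a \ind^K_N M$.
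\end{prop}

\begin{proof}
Choose $M$ such that $\tp(N/M)$ is extremal and existentially closed over $e$. Let $\lambda = (2^{|T|+|M|+|N|+|a|})^+$, and let $\langle a_\alpha : \alpha<\lambda\rangle$ be an heir sequence over $N$ beginning with $a$. Since $(a_\alpha,Na_{<\alpha}) \in \cl_e(a/N)$, Corollary \ref{classind} gives $a_\alpha \ind^K_e Na_{<\alpha}$ for all $\alpha$.

\textbf{Claim}: There is a sequence $\langle a'_\alpha : \alpha<\lambda\rangle$ such that, for every $\alpha$,
\begin{enumerate}[(a)]
\item $a'_{\leq\alpha} \equiv_N a_{\leq\alpha}$;
\item $\tp(Na'_{\leq\alpha}/M)$ is extremal over $e$;
\item $a'_\alpha \ind^K_M N$.
\end{enumerate}

\emph{Proof of claim}: Suppose $a'_{<\alpha}$ has been chosen, and put $c = Na'_{<\alpha}$. Then $\tp(c/M)$ is extremal over $e$, using Lemma \ref{extremal}(2) at limit stages. By Lemma \ref{ec}, there is $M' \supseteq M$ such that $\cl_e(c/M') = \cl_e(c/M)$ and $\tp(c/M')$ is existentially closed over $e$. In particular $(N,M') \in \cl_e(N/M)$. Since $\tp(N/M)$ is existentially closed, $M' \ind^u_M N$. Hence $N \ind^K_M M'$.

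Choose $b$ with $a'_{<\alpha}b \equiv_N a_{\leq\alpha}$, so that $b \ind^K_e c$. By Lemma \ref{lifting}, there is $a'_\alpha \equiv_{ec} b$ such that $a'_\alpha \ind^K_{M'} c$ and $\tp(a'_\alpha c/M')$ is extremal over $e$. Then (a) holds, and (b) holds because extremality passes to the submodel $M$. Finally, we have $N \ind^K_M M'$ and $N \ind^K_{M'} a'_\alpha$. Transitivity over models and symmetry give (c). \qed

By the choice of $\lambda$, there are $\alpha_0 < \alpha_1 < \cdots$ such that all the $a'_{\alpha_i}$ have the same type over $MN$. Put $a' = a'_{\alpha_0}$. The sequence $\langle a'_{\alpha_i} : i<\omega\rangle$ is an heir sequence over $N$. The type $\tp(Ma'/N)$ is consistent along it, as $M$ itself shows. By Fact \ref{models}(5), $M \ind^K_N a'$, so $a' \ind^K_N M$. We also know that $a' \ind^K_M N$ and that $\tp(a'/M)$ is extremal over $e$. An automorphism over $N$ taking $a'$ to $a$ carries $M$ to the required model.
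\end{proof}

\begin{cor}\label{basechange}
Suppose $a \ind^K_e f$ and $r(x,y)$ is a partial type over $e$. Then $r(x,a)$ Kim-divides over $e$ if and only if it Kim-divides over $ef$.
\end{cor}

\begin{proof}
Take $N$ as in Lemma \ref{biggerbase}, and then $M$ as in Proposition \ref{mutual}. By Corollary \ref{computing}(1), Kim-dividing of $r(x,a)$ over $e$ is computed over $M$, and Kim-dividing over $ef$ is computed over $N$. These agree by Lemma \ref{twomodels}.
\end{proof}

\begin{thm}\label{transitivity}
If $a \ind^K_e f$ and $a \ind^K_{ef} c$, then $a \ind^K_e fc$.
\end{thm}

\begin{proof}
Take $N$ as in Lemma \ref{biggerbase}. By symmetry, $c \ind^K_{ef} a$. By Corollary \ref{computing}(2), after moving $N$ by an automorphism over $efa$, we may assume $c \ind^K_N a$. Then $\tp(Nc/ea)$ does not Kim-divide over $N$. Since $a \ind^K_e N$, Corollary \ref{basechange} shows that it does not Kim-divide over $e$. Thus $Nc \ind^K_e a$. As $N$ contains a representative of $f$, symmetry and monotonicity finish the proof.
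\end{proof}

\section{$\ind^K$-Morley sequences are witnesses}

Witnessing follows by moving an initial segment of the sequence into the base. The rest of the sequence then becomes a $C$-sequence, and Corollary \ref{basechange} ensures that Kim-dividing has not changed.

\begin{thm}\label{witnessing}
Suppose $I = \langle a_i : i<\omega\rangle$ is an $\ind^K$-Morley sequence over $e$, and $r(x,y)$ is a partial type over $e$. Then $r(x,a_0)$ Kim-divides over $e$ if and only if $r$ is inconsistent along $I$.
\end{thm}

\begin{proof}
Choose a representative $d$ of $e$ over which $I$ is indiscernible, and extend $I$ to a $d$-indiscernible sequence $\langle a_i : i<\omega+\omega\rangle$. Put $B = a_{<\omega}$ and $J = \langle a_{\omega+j} : j<\omega\rangle$. By finite character, $a_\omega \ind^K_e B$. Choose $M$ such that $C = \cl_{eB}(a_\omega/M)$ is extremal.

We check that $J$ is a $C$-sequence. It is indiscernible over $dB$. Fix $j$, and let $\Gamma(y,z_0,\ldots,z_{j-1})$ be a partial type with parameters in $dB$ which defines membership in $C$. Any $\gamma \in \Gamma$ has its parameters in $da_{<n}$ for some $n<\omega$. Since $B \subseteq M$, the formula $\gamma$ holds of $(a_\omega,a_n,\ldots,a_{n+j-1})$. By indiscernibility over $d$, it holds of $(a_{\omega+j},a_\omega,\ldots,a_{\omega+j-1})$, as required.

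By Lemma \ref{oneclass} and Corollary \ref{computing}(1), $r$ is inconsistent along $J$ if and only if $r(x,a_\omega)$ Kim-divides over $eB$. By Corollary \ref{basechange}, this holds if and only if $r(x,a_\omega)$ Kim-divides over $e$. Since $J \equiv_e I$, we are done.
\end{proof}

\begin{cor}
An $e$-indiscernible sequence $I = \langle a_i : i<\omega\rangle$ is $\ind^K$-Morley over $e$ if and only if it is a witness, meaning that every partial type $r$ over $e$ for which $r(x,a_0)$ Kim-divides over $e$ is inconsistent along $I$.
\end{cor}

\begin{proof}
One direction is Theorem \ref{witnessing}. Conversely, $\tp(a_{<i}a_i/e)$ is consistent along $\langle a_j : j \geq i\rangle$, and hence along $I$. So if $I$ is a witness, then $a_{<i} \ind^K_e a_i$, and we apply symmetry.
\end{proof}

\section{Transitivity and witnessing imply NSOP$_1$}\label{conversesection}

Here $T$ is arbitrary, so the two definitions over a model have not been identified. The counterexamples of Kaplan and Ramsey apply to both.

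\begin{prop}\label{converse}
If $T$ has SOP$_1$, then statements (2) and (3) of the main theorem fail for Definition \ref{newdef}, already over models.
\end{prop}

\begin{proof}
The proof of Corollary \ref{computing} shows, in any theory, that $\tp(b/M)$ is extremal over $M$. So Kim-dividing or Kim-forking over $M$ in the sense of Definition \ref{olddef} implies the same in the sense of Definition \ref{newdef}. On the other hand, a type which Kim-forks over $M$ in the sense of Definition \ref{newdef} forks over a model containing $M$, and hence forks over $M$. So $a \ind^K_M b$ holds in that sense whenever $\tp(a/Mb)$ has a global $M$-invariant extension.

By \cite[Proposition 4.3]{KR21}, there are $M \prec N$, $a$ and $c$ such that $a \ind^u_M N$ and $a \ind^u_N c$, while $\tp(a/Nc)$ Kim-forks over $M$. This refutes (2). By \cite[Theorem 3.16]{KR20}, some formula $\varphi(x;b)$ Kim-divides over a model $M$, although $\varphi$ is consistent along a Morley sequence in a global $M$-invariant extension of $\tp(b/M)$. This refutes (3).
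\end{proof}

\section{Applications}\label{applications}

We again assume that $T$ is NSOP$_1$.

\subsection{The independence theorem}

As in simple theories, we pass from types over models to Lascar strong types one step at a time. Lemma \ref{lifting} supplies a suitable model for each step.

\begin{lem}\label{weakamalgamation}
\text{ }
\begin{enumerate}
\item If $a \ind^K_e b$, then for any $c$ there is $a' \equiv^L_{eb} a$ with $a' \ind^K_e bc$.
\item If $a \ind^K_e b$ and $a \ind^K_e c$, then there is $b' \equiv^L_{ea} b$ with $a \ind^K_e b'c$ and $b' \ind^K_e c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By extension and an automorphism, there is a model $N$ over $eb$ with $a \ind^K_e N$. By extension again, there is $a' \equiv_N a$ with $a' \ind^K_e Nc$.

(2) By symmetry and extension, there is a model $N$ over $ea$ with $N \ind^K_e c$. By (1), we may assume $b \ind^K_e N$. By Theorem \ref{symmetry}, choose $M$ such that $\tp(Nc/M)$ is extremal over $e$ and $N \ind^K_M c$. By Corollary \ref{computing}(2), there is $b_1 \equiv_N b$ with $b_1 \ind^K_M N$.

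Choose $N_2b_2 \equiv_M Nb_1$ with $b_2 \ind^K_M c$. The independence theorem over $M$ gives $N_3$ with $N_3 \equiv_{Mb_2} N_2$, $N_3 \equiv_{Mc} N$ and $N_3 \ind^K_M b_2c$. Moving $N_3$ to $N$ over $Mc$, we obtain $b' \equiv_{MN} b_1$ with $b' \ind^K_M c$ and $b'c \ind^K_M N$. Both $\tp(c/M)$ and $\tp(N/M)$ are extremal over $e$. Hence $b' \ind^K_e c$ and $b'c \ind^K_e N$. Finally, $b' \equiv_N b$ implies $b' \equiv^L_{ea} b$.
\end{proof}

\begin{thm}\label{IT}
Suppose $a_0 \equiv^L_e a_1$, $a_0 \ind^K_e b$, $a_1 \ind^K_e c$ and $b \ind^K_e c$. Then there is $a$ with $a \equiv^L_{eb} a_0$, $a \equiv^L_{ec} a_1$ and $a \ind^K_e bc$.
\end{thm}

\begin{proof}
By extension and symmetry, $b$ and $c$ can be enlarged to models over $e$ which are independent over $e$. By Lemma \ref{weakamalgamation}(1), we can make $a_0$ and $a_1$ independent from the respective models without changing their Lascar strong types over $eb$ and $ec$. So we may assume that $b$ and $c$ enumerate models over $e$. It then suffices to arrange $a \equiv_{eb} a_0$, $a \equiv_{ec} a_1$ and $a \ind^K_e bc$.

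Let $p(x,y) = \tp(a_0b/e)$ and $q(x,z) = \tp(a_1c/e)$. Call $b'$ \emph{good} if $p(x,b') \cup q(x,c)$ has a realization $a$ with $a \ind^K_e b'c$. This depends only on $\tp(b'/ec)$. We must show that $b$ is good.

\textbf{Claim 1}: If $b'$ is good, $c \ind^K_e b'b''$, and $b' \equiv_N b''$ for some model $N$ over $e$, then $b''$ is good.

\emph{Proof of claim}: By Lemmas \ref{extremal}(1) and \ref{ec}, choose $M$ such that $\tp(b'b''/M)$ is extremal and existentially closed over $e$, with class contained in $\cl_e(b'b''/N)$. Then $b' \equiv_M b''$, by Lemma \ref{classes}(2). By Lemma \ref{lifting}, after moving $M$ over $eb'b''$, we may assume that $c \ind^K_M b'b''$ and that $\tp(b'b''c/M)$ is extremal over $e$.

Since $b'$ is good, Corollary \ref{computing}(2) gives $a \models p(x,b') \cup q(x,c)$ with $a \ind^K_M b'c$. Choose $a'$ with $a'b'' \equiv_M ab'$. The independence theorem over $M$ gives $a''$ with $a'' \equiv_{Mb''} a'$, $a'' \equiv_{Mc} a$ and $a'' \ind^K_M b''c$. As $\tp(b''c/M)$ is extremal over $e$, we have $a'' \ind^K_e b''c$. So $b''$ is good. \qed

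\textbf{Claim 2}: If $b'$ is good, $b' \equiv^L_e b''$, $c \ind^K_e b'$ and $c \ind^K_e b''$, then $b''$ is good.

\emph{Proof of claim}: By Lemma \ref{weakamalgamation}(2), we may replace $b''$ by a tuple with the same Lascar strong type over $ec$ and assume $c \ind^K_e b'b''$. Choose $b' = b^0,\ldots,b^n = b''$ such that consecutive terms have the same type over some model over $e$. By extension, after moving this chain over $eb'b''$, we may assume $c \ind^K_e b^0 \ldots b^n$. Now apply Claim 1 to each step. \qed

Choose $b_1$ with $a_1b_1 \equiv^L_e a_0b$. By Lemma \ref{weakamalgamation}(2), there is $b' \equiv^L_{ea_1} b_1$ with $a_1 \ind^K_e b'c$ and $b' \ind^K_e c$. Then $a_1$ shows that $b'$ is good. Since $b' \equiv^L_e b$, Claim 2 shows that $b$ is good.
\end{proof}

\subsection{G-compactness}

Recall that $T$ is \emph{G-compact over $e$} if $\equiv^L_e$ is type-definable on tuples of every length. The usual argument from simplicity theory, used in \cite{DKR22} under the existence axiom, now applies in general.

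\begin{cor}
Every NSOP$_1$ theory is G-compact over every $e$. More precisely, $a \equiv^L_e b$ if and only if there is $c$ such that each of the pairs $(a,c)$ and $(b,c)$ begins an $e$-indiscernible sequence.
\end{cor}

\begin{proof}
The stated condition is type-definable and implies $a \equiv^L_e b$. Conversely, suppose $a \equiv^L_e b$. By existence and Lemma \ref{weakamalgamation}(1), choose $c \equiv^L_e a$ with $c \ind^K_e ab$. We show that $(a,c)$ begins an $e$-indiscernible sequence. The argument for $(b,c)$ is the same.

Starting with $a_0 = a$, we construct $a_n \equiv^L_e a$ such that $a_n \ind^K_e a_{<n}$ and $a_ia_n \equiv_e ac$ for all $i<n$. Given $a_{\leq n}$, choose $c'$ with $a_nc' \equiv^L_e ac$. Then $c' \equiv^L_e a_n$ and $c' \ind^K_e a_n$. Theorem \ref{IT} gives $a_{n+1} \ind^K_e a_{\leq n}$ with $a_{n+1} \equiv^L_{ea_{<n}} a_n$ and $a_{n+1} \equiv^L_{ea_n} c'$, which continues the construction. We conclude by Ramsey's theorem, compactness and an automorphism.
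\end{proof}

\subsection{Other descriptions of Kim-independence}

We finish by describing $\ind^K$ over a set $A$ without reference to the fundamental order. Global partial types are taken to be consistent and closed under logical consequence. A \emph{Morley sequence} of an $A$-invariant global partial type $\pi$ is an $A$-indiscernible sequence with $b_i \models \pi|_{Ab_{<i}}$ for all $i$.

For a tuple $b$, let $\pi_b(y)$ be generated by the conditions ``$y \equiv_A b$ and $c \ind^K_A y$'', for all tuples $c$. By Corollary \ref{basic} and symmetry, $\pi_b$ is an $A$-invariant global partial type, and $b' \models \pi_b|_{Ac}$ if and only if $b' \equiv_A b$ and $c \ind^K_A b'$. So its Morley sequences are exactly the $\ind^K$-Morley sequences in $\tp(b/A)$.

\begin{prop}
Let $\varphi(x;y) \in L(A)$. The following are equivalent:
\begin{enumerate}
\item $\varphi(x;b)$ Kim-divides over $A$.
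\item There is an $A$-invariant global partial type $\pi \supseteq \tp(b/A)$ such that $\varphi$ is inconsistent along every Morley sequence of $\pi$.
\end{enumerate}
If $\tp(b/A)$ does not fork over $A$, they are also equivalent to Kim-dividing in the sense of \cite{DKR22}.
\end{prop}

\begin{proof}
For (1)$\implies$(2), take $\pi = \pi_b$ and apply Theorem \ref{witnessing}.

Assume (2), and let $B \supseteq A$. By invariance, $\pi|_B$ does not divide over $A$. So it does not Kim-divide over a model $M \supseteq A$ for which $\tp(B/M)$ is extremal over $A$. By Fact \ref{models}(1) and Corollary \ref{computing}(2), it has a realization $b'$ with $b' \ind^K_A B$. Iterating this and applying the Erd\H{o}s--Rado theorem, we obtain a Morley sequence of $\pi$ which is $\ind^K$-Morley over $A$. Theorem \ref{witnessing} gives (1).

Finally, non-forking Morley sequences over $A$ are $\ind^K$-Morley by Remark \ref{setremark}. So the last assertion also follows from Theorem \ref{witnessing}.
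\end{proof}

We recall the definitions from \cite{KRS23}. An $A$-invariant global partial type $\pi$ is \emph{ind-definable} over $A$ if the condition $y \models \pi|_{Az}$ is type-definable over $A$ in the variables $(y,z)$. It is \emph{generically stable} over $A$ if, in addition, whenever $b_i \models \pi|_{Ab_{<i}}$ for all $i<\omega$, each formula of $\pi$ holds of all but finitely many $b_i$. One writes $a \ind^{\mathrm{GS}}_A b$ if $b \models \pi|_A$ implies $b \models \pi|_{Aa}$ for every such $\pi$.

\begin{thm}
In an NSOP$_1$ theory, $a \ind^K_A b$ if and only if $a \ind^{\mathrm{GS}}_A b$, for every set $A$. In particular, $\ind^{\mathrm{GS}}$ is symmetric and is transitive on both sides.
\end{thm}

\begin{proof}
We first show that $\pi_b$ is generically stable over $A$. It is ind-definable by Corollary \ref{basic}(4). Suppose that $b_i \models \pi_b|_{Ab_{<i}}$ for all $i$, and that some $\psi(y,c) \in \pi_b$ fails for infinitely many $b_i$. By Ramsey's theorem and ind-definability, we may assume that the sequence is $Ac$-indiscernible and that $\psi(y,c)$ fails on all of it. The sequence is $\ind^K$-Morley over $A$, so $c \ind^K_A b_0$ by Theorem \ref{witnessing}. Hence $b_0 \models \pi_b|_{Ac}$, a contradiction. It follows that $a \ind^{\mathrm{GS}}_A b$ implies $b \models \pi_b|_{Aa}$, that is, $a \ind^K_A b$.

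Conversely, suppose $a \ind^K_A b$, and let $\pi$ be generically stable over $A$ with $b \models \pi|_A$. Choose a model $N \supseteq A$ with $b \models \pi|_N$, and an extremal class $C \subseteq \cl_A(b/N)$. By ind-definability and Lemma \ref{classes}(2), every $C$-sequence is a Morley sequence of $\pi$. By Lemma \ref{oneclass}, $\tp(ab/A)$ is consistent along $C$-sequences, so some $C$-sequence beginning with $b$ is $Aa$-indiscernible. Generic stability now gives $b \models \pi|_{Aa}$.
\end{proof}

\end{document}
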